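\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Oo}{\mathrm{O}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\rd}{g_{\mathrm{rd}}}

\title[Chains of positively curved exotic spheres]{An infinite totally geodesic chain of positively curved exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

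\begin{document}

\begin{abstract}
There is an infinite sequence of exotic spheres $\Sigma^{11}\subset\Sigma^{19}\subset\Sigma^{27}\subset\cdots$ with strictly positive sectional curvature in which each term is a totally geodesic submanifold of the next. Moreover, every homotopy sphere of dimension $7$, $8$ or $13$, and an exotic sphere in each of infinitely many further dimensions, has a positively curved metric containing a round hemisphere. These results give negative answers to Grove's questions on totally geodesic submanifolds of codimensions one and two, and to his question on chains in its Riemannian sense. We use a concave fibre radius to join the round metric to its pullback by an exotic diffeomorphism through positively curved metrics. Such a path fills the round sphere with a positively curved disk. Two copies of this disk are glued by a rotation which cancels the twist of the ambient sphere and doubles the twist of a submanifold. The ambient metric can then be deformed to the round one, which allows the construction to be repeated.
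\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

We construct an infinite sequence of positively curved exotic spheres, each totally geodesic of codimension eight in the next. The geometric step converts an equivariant twist into a path of positively curved metrics. The topological step keeps this twist on a submanifold while removing it from the ambient sphere.

By Wilking's connectedness lemma \cite{Wi1}, the inclusion of a closed totally geodesic submanifold of codimension $k$ in a closed positively curved $n$-manifold is $(n-2k+1)$-connected. Grove \cite[Problems~2--4]{Gr} asked whether small codimension also determines the smooth structure. All manifolds in his three questions are closed and positively curved.
\begin{enumerate}
\item Is a manifold with a totally geodesic hypersurface diffeomorphic to the standard sphere or to real projective space?
\item Is a simply connected manifold with a totally geodesic submanifold of codimension two diffeomorphic to the standard sphere or to complex projective space?
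\item Are the rank one symmetric spaces the only \emph{chains}, that is, infinite sequences $M_1\subset M_2\subset\cdots$ of totally geodesic inclusions of fixed codimension?
\end{enumerate}
The second question has a positive answer when the submanifold is fixed by a circle of isometries \cite{GS}. Chains produced by large isometry groups are the main tool in \cite{Wi2}, where their terms are shown to be tangentially homotopy equivalent to rank one symmetric spaces.

Recent preprints put positive curvature on exotic spheres in dimension $7$ \cite{HLY}, dimensions $8$ and $10$ \cite{GG}, dimension $11$ \cite{DHZ}, dimension $13$ \cite{CDN}, and infinitely many dimensions congruent to $3$ modulo $4$ \cite{GG2}. These results concern one sphere at a time. In a chain, the metric on each term must be fixed once and then extended to infinitely many higher dimensions.

\begin{thmA}
There is an infinite sequence of closed Riemannian manifolds of strictly positive sectional curvature
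\[
S^7\subset\Sigma^{11}\subset S^{15}\subset\Sigma^{19}\subset S^{23}\subset\Sigma^{27}\subset\cdots,
\]
each of which is a totally geodesic Riemannian submanifold of the next. Every $\Sigma^{8j+3}$ is an exotic sphere. Every $S^{8j+7}$ is a standard sphere whose metric can be deformed to a round metric through positively curved metrics.
\end{thmA}

The exotic spheres cited above arise from equivariant twists of the unit sphere in an orthogonal $S^3$-module. Following \cite{GG2}, we call manifolds of this kind star spheres; the definition is recalled in Section~\ref{sec:preliminaries}.

\begin{thmB}
Let $\Sigma^n$, $n\ge7$, be a connected sum of star spheres, each associated with a module that has a nonzero fixed vector. Then $\Sigma^n$ has a metric of strictly positive sectional curvature which contains an isometric copy of the closed unit hemisphere of dimension $n$.
\end{thmB}

\begin{corC}
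The following manifolds have positively curved metrics with totally geodesic round spheres of every positive codimension:
\begin{enumerate}
\item[(a)] all homotopy spheres of dimensions $7$, $8$ and $13$;
\item[(b)] the homotopy $10$-spheres of order three;
\item[(c)] an exotic sphere in each dimension $n\equiv3\pmod4$ with $n\ge11$ and $n\not\equiv255\pmod{256}$.
\end{enumerate}
Questions \textup{(1)--(3)}, as stated above, all have negative answers.
\end{corC}
\begin{proof}
Write $\HH$ for the module given by left multiplication, $\im\HH$ for the adjoint module, and $\R^k$ for a trivial module. The groups of homotopy spheres in (a) and (b) are generated by star spheres for
\[
\R\oplus\im\HH\oplus\im\HH,\qquad
\R\oplus\HH\oplus\im\HH,\qquad
\R^6\oplus\HH\oplus\im\HH,\qquad
\R^3\oplus\HH\oplus\im\HH,
\]
respectively; see \cite{DPR,DR} for dimension $7$, \cite{Sp,CS,GG} for dimensions $8$ and $10$, and \cite{CDN} for dimension $13$. The spheres in (c) are star spheres for $\R^3\oplus\HH^b$ \cite[Theorem~A]{GG2}. Each module has a fixed vector, so Theorem~B applies. The boundary of the hemisphere and its great subspheres are totally geodesic. This answers (1) and (2). The exotic terms in Theorem~A form a chain of codimension eight, which answers (3).
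\end{proof}

There are two limits to these statements. All our examples are homeomorphic to spheres, so they say nothing about topological versions of the questions. Also, the inclusions in Theorem~A preserve the Riemannian metric and have zero second fundamental form, which is the hypothesis of the connectedness lemma. Grove's wording of (3) can be read as asking in addition that they preserve global distances. We do not prove that stronger property.

\subsection*{The reflected twist and its smooth structure}
We use the modules
\[
E=\R^3\oplus\HH^b\ \subset\ V=\R^3\oplus\HH^{b+1},\qquad b\text{ even},
\]
and an equivariant twist $\sigma$ of $S(V)$ which restricts to a twist $\sigma_E$ of $S(E)$. Let $Q$ change the signs of one coordinate in $E$ and one coordinate in $E^\perp$. Since $Q$ is a rotation of $V$, the commutator of $Q$ and $\sigma$ is isotopic to the identity. On $E$, however, $Q$ is a reflection, and the commutator represents twice the class of $\sigma_E$, up to sign. Galaz-Garc\'{\i}a's formula for the Eells--Kuiper invariant \cite{GG2} shows that this class is nonzero for a suitable $\sigma$.

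Each twist therefore has to extend over only one extra copy of $\HH$. We then discard it and use a new twist for the next exotic term.

\subsection*{The metric construction and its relation to earlier work}
The main curvature input is the observation behind the compatible-disk method of \cite{HLY,GG,DHZ,CDN}. If the fibres of an $S^3$-bundle are small and their radius is sufficiently concave, then any given connection produces positive curvature. We use it in the form proved by Chen, Deng and Ni \cite[Proposition~5.3]{CDN}, together with their estimates for horizontal planes in a doubly warped product. Those papers apply the observation to one connection on a twisted bundle. We apply it on a trivial bundle to a path of connections whose endpoints are gauge equivalent. The output is a path of positively curved metrics on a standard sphere, and it respects invariant subspheres.

We turn paths into disks by slowly varying warped products. This is a familiar device for scalar curvature \cite{GL} and Ricci curvature \cite{CN}. Related suspension arguments for sectional curvature, due to Grove--Wilhelm and to Wilking, are described in \cite[\S3]{Gr}. We prove the version needed here.

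Section~\ref{sec:preliminaries} states the results we quote. Section~\ref{sec:construction} chooses the twist, and Section~\ref{sec:topology} identifies the exotic submanifold. The metrics are constructed in Section~\ref{sec:geometry}, which ends with the proofs of Theorems~A and~B.

\section{Preliminaries}\label{sec:preliminaries}

Throughout, ``positively curved'' refers to strictly positive sectional curvature. The unit sphere of a Euclidean space $V$ is $S(V)$, and its round metric is $\rd$.

\subsection{Twisted spheres and star spheres}
Let $n\ge7$. For an orientation-preserving diffeomorphism $\varphi$ of $S^{n-1}$ put $\Sigma(\varphi)=D^n\cup_\varphi D^n$. The assignment $\varphi\mapsto\Sigma(\varphi)$ is a homomorphism to the group $\Theta_n$ of homotopy spheres \cite{KM}. It is invariant under isotopy and vanishes on $\SO(n)$. If $R$ is a reflection, then
\begin{equation}\label{eq:reflection}
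\Sigma(R^{-1}\varphi R)=-\Sigma(\varphi).
\end{equation}

Let $V$ be an orthogonal $S^3$-module of dimension $n$. A smooth map $\beta:S(V)\to S^3$ is \emph{equivariant} if $\beta(qy)=q\beta(y)q^{-1}$. In that case
\[
\sigma_\beta(y)=\beta(y)^{-1}y
\]
is an orientation-preserving diffeomorphism of $S(V)$ which maps each orbit to itself. The \emph{star sphere} of $\beta$ is $\Sigma_\beta=\Sigma(\sigma_\beta)$. Its class depends only on the equivariant homotopy class of $\beta$, and it does not change if $\beta$ is replaced by $-\beta$; see \cite{DR} and \cite[Lemma~2.1]{GG2}.

\subsection{The Eells--Kuiper invariant}
The invariant $\mu\in\mathbb Q/\Z$ of \cite{EK} is additive under connected sum and vanishes on the standard sphere. Put $V_b=\R^3\oplus\HH^b$. An equivariant map $\beta$ on $S(V_b)$ has an integer \emph{slice degree} $k(\beta)$, defined in \cite{GG2} from the restriction of $\beta$ to $S(\R^3\oplus\HH)$. In particular, restriction from $S(V_{b+1})$ to $S(V_b)$ preserves it.

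\begin{theorem}[Galaz-Garc\'{\i}a {\cite[Theorem~C and \S4]{GG2}}]\label{thm:gg}
Let $b\ge2$ and $m=b+1$. Put $a_m=1$ for even $m$ and $a_m=2$ for odd $m$.
\begin{enumerate}
\item For every equivariant $\beta$ on $S(V_b)$ one has $\mu(\Sigma_\beta)=k(\beta)\,r_b$, where $a_mr_b$ is the coefficient of $y^{2m}$ in
\begin{equation}\label{eq:series}
\frac{y\sqrt{1+y^2/4}}{2\arsinh(y/2)}
+\frac1{2^{2m+1}(2^{2m-1}-1)}\cdot\frac{y}{(1+y^2)\artanh y}.
\end{equation}
\item Let $k_0(b)$ be the product of the exponents of the finite groups $\pi_{4j+2}(S^3)$, $1\le j\le b-1$. There is an equivariant map on $S(V_b)$ with slice degree $k_0(b)$.
\end{enumerate}
\end{theorem}

\subsection{Paths of metrics}
A \emph{path} is a smooth family of positively curved metrics on a closed manifold, indexed by $[0,1]$. Before concatenating paths we make them stationary near their ends. A metric on a sphere is \emph{deformable} if a path joins it to a metric of constant curvature one.

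For a subspace $E\subset V$, let $\iota_E$ be the involution equal to $1$ on $E$ and to $-1$ on $E^\perp$.
\begin{definition}
A path on $S(V)$ is \emph{adapted to $E$} if there is an $\iota_E$-invariant neighbourhood of $S(E)$ on which $\iota_E$ is an isometry of every metric in the path.
\end{definition}

A rotationally symmetric metric $dt^2+F(t)^2\rd$, $0\le t\le\ell$, on a sphere is positively curved exactly when $-F''/F$ is positive on $[0,\ell]$, including its limits at the poles. Every such metric can be joined to $\rd$ by a path of rotationally symmetric metrics. To see this, isotope the polar angle until it is proportional to $t$, rescale so that $\ell=\pi$, and interpolate linearly between $F$ and $\sin t$. If the metric is symmetric about the equator, this path can be chosen symmetric as well.

\subsection{Connection metrics}
Give $S^3$ its metric of curvature one. For a principal connection $\omega$, let $\Omega$ denote its curvature and $D\Omega$ the covariant derivative of $\Omega$.

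\begin{proposition}[Chen--Deng--Ni {\cite[Proposition~5.3]{CDN}}]\label{prop:connection}
Let $P\to U$ be a principal $S^3$-bundle over a compact positively curved manifold $(U,g_U)$, possibly with boundary. For every $M>0$ there is $\Lambda>0$ with the following property. If $-\Hess\Phi\ge\Lambda g_U$, then there is $\varepsilon_0>0$ such that
\[
g_U+\varepsilon e^{\varepsilon\Phi}|\omega|^2
\]
is a positively curved metric on $P$ for all $0<\varepsilon<\varepsilon_0$ and all connections $\omega$ with $|\Omega|,|D\Omega|\le M$.
\end{proposition}

The proposition is stated in \cite{CDN} for one connection. The explicit constants in its proof depend on that connection only through upper bounds for $|\Omega|$ and $|D\Omega|$, which gives the uniform statement above.

\section{The equivariant construction}\label{sec:construction}

The curvature argument needs a twist supported in a small cap. The submanifold will be totally geodesic if the twist is also symmetric near it. We first arrange both properties and then fix the data for Theorem~A.

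\subsection{A normal form}
Let $V$ be an orthogonal $S^3$-module, let $e\in V$ be a fixed unit vector, and let $E\subset V$ be a submodule containing $e$. The case $E=V$ is allowed.

\begin{lemma}\label{lem:normal}
Up to sign, every equivariant map on $S(V)$ is equivariantly homotopic to a map $\beta$ such that
\begin{enumerate}
\item[(a)] $\beta=1$ at all points at distance at least $\pi/4$ from $-e$;
\item[(b)] $\beta\circ\iota_E=\beta$ on a neighbourhood of $S(E)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta_0$ be the given map. Its value at $e$ is central, so after a change of sign $\beta_0(e)=1$. Choose a smooth $\chi:[0,1]\to[0,1]$ which vanishes near $0$ and equals $1$ on $[1/2,1]$. For a unit vector $y+w$ with $y\in E$ and $w\in E^\perp$, put
\[
p(y+w)=\frac{y+\chi(|w|)w}{|y+\chi(|w|)w|}.
\]
Let $c$ be a smooth self-map of $S(V)$ which changes only the polar angle from $e$, is the identity near $-e$, and sends the set in (a) to $e$. Both $p$ and $c$ are equivariant and equivariantly homotopic to the identity. We have $p\circ\iota_E=p$ near $S(E)$. The map $c$ commutes with $\iota_E$ and preserves $S(E)$. Hence $\beta=\beta_0\circ p\circ c$ satisfies (a) and (b).
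\end{proof}

\subsection{The twist and the rotation}\label{subsec:data}
Let $b\ge2$ be even, and take $E=V_b$, $V=V_{b+1}$ and a unit vector $e\in\R^3$. By Theorem~\ref{thm:gg}(2) there is an equivariant map on $S(V)$ with slice degree $k_0(b+1)$. Let $\beta$ be a normal form of it, as in Lemma~\ref{lem:normal}, and put $\sigma=\sigma_\beta$. This diffeomorphism preserves $S(E)$; call its restriction $\sigma_E$. The homotopy to the normal form restricts to $S(E)$, so Theorem~\ref{thm:gg}(1) gives
\begin{equation}\label{eq:mu}
\mu\bigl(\Sigma(\sigma_E)\bigr)=k_0(b+1)\,r_b.
\end{equation}

Choose a reflection $R$ of $E$ and a reflection $R'$ of $E^\perp$, and put
\[
Q=R\oplus R'\in\SO(V).
\]
Then $Q$ preserves $E$ and commutes with $\iota_E$. It need not commute with the $S^3$-action.

\section{The diffeomorphism type}\label{sec:topology}

The submanifold in Section~\ref{sec:geometry} will be the twisted sphere of $R^{-1}\sigma_ER\sigma_E^{-1}$. We show now that it is exotic. Write $v$ for the $2$-adic valuation. The following lemma is a case of the valuation formula in \cite{GG2}, and this case has a short direct proof.

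\begin{lemma}\label{lem:valuation}
If $b\ge2$ is even, then $v(r_b)=-2b-2$.
\end{lemma}
\begin{proof}
Put $z=y^2$ and $m=b+1$, so that $m\ge3$ is odd. The first term of \eqref{eq:series} is the reciprocal of
\[
\sum_{j\ge0}\frac{(-1)^jz^j}{(2j+1)\binom{2j}{j}}.
\]
Since $v\bigl(\binom{2j}{j}\bigr)\le j$, this is a power series in $z/2$ with $2$-integral coefficients and constant term one. The same is then true of its reciprocal. The coefficient of $z^m$ in the first term therefore has valuation at least $-m$.

For the second term we use $(2j+1)^{-1}\equiv2j+1\pmod8$ in the $2$-adic integers. Modulo $8$,
\[
\frac{y}{(1+y^2)\artanh y}
=\Bigl((1+z)\sum_{j\ge0}\frac{z^j}{2j+1}\Bigr)^{-1}
\equiv\frac{(1-z)^2}{(1+z)^2}
=1+4\sum_{j\ge1}(-1)^jjz^j.
\]
As $m$ is odd, the coefficient of $z^m$ here has valuation exactly $2$. The second term of \eqref{eq:series} thus contributes valuation $1-2m$, which is less than $-m$. Division by $a_m=2$ gives $v(r_b)=-2m$.
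\end{proof}

\begin{proposition}\label{prop:exotic}
The homotopy $(4b+3)$-sphere $\Sigma(R^{-1}\sigma_ER\sigma_E^{-1})$ is exotic.
\end{proposition}
\begin{proof}
By \eqref{eq:reflection} its class is $-2\Sigma(\sigma_E)$. By \eqref{eq:mu} its Eells--Kuiper invariant is $-2k_0(b+1)r_b$. The integer $k_0(b+1)$ is a product of the exponents of $b$ homotopy groups of $S^3$. None of these groups has an element of order eight \cite[Corollary~1.22]{Ja}, so $v(k_0(b+1))\le2b$. Lemma~\ref{lem:valuation} now gives
\[
v\bigl(2k_0(b+1)r_b\bigr)\le1+2b-(2b+2)=-1.
\]
The invariant is not an integer, so the sphere is not standard.
\end{proof}

\section{The positively curved metrics}\label{sec:geometry}

There are three tools. The first joins $\rd$ to its pullback by a twist. The second builds a disk from a path. The third places a given deformable metric inside a sphere of higher dimension. We prove them in this order and then assemble the chain.

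\subsection{A path of metrics from a path of connections}

\begin{theorem}\label{thm:path}
Let $V$, $E$ and $e$ be as in Lemma~\ref{lem:normal}, with $\dim V\ge7$, and let $\beta$ be in normal form. Then there is a path on $S(V)$ from $\rd$ to $\sigma_\beta^*\rd$ which is adapted to $E$.
\end{theorem}

\begin{proof}
Write $V=\R e\oplus V_0$. Let $B$ denote $S(V)$ with a rotationally symmetric metric
\[
g_B=dt^2+F(t)^2\rd,\qquad0\le t\le\ell,
\]
where $t$ is the distance from $e$. We require $g_B$ to agree with the round metric on the hemisphere centred at $-e$. The function $F$ and a fibre radius $r(t)>0$ will be chosen below.

\emph{The connections.} On $P=B\times S^3$ consider, for $0\le\lambda\le1$, the connections and metrics
\[
\omega_\lambda=u^{-1}du+\lambda\,u^{-1}(\beta^{-1}d\beta)u,
\qquad G_\lambda=g_B+r^2|\omega_\lambda|^2.
\]
Because $\beta$ is equivariant, the free action $q\star(y,u)=(qy,qu)$ preserves each $\omega_\lambda$. The map $(y,u)\mapsto u^{-1}y$ identifies the quotient with $S(V)$. Let $k_\lambda$ be the quotient metric of $G_\lambda$.

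The gauge transformation $(y,u)\mapsto(y,\beta(y)u)$ commutes with $\star$ and pulls $\omega_0$ back to $\omega_1$. It induces $\sigma_\beta$ on the quotient. Therefore
\begin{equation}\label{eq:gauge}
k_1=\sigma_\beta^*k_0.
\end{equation}
By O'Neill's formula \cite{ON}, $k_\lambda$ is positively curved if $G_\lambda$ is positive on all planes orthogonal to the $\star$-orbits. We call these planes horizontal.

Let $U$ be the closed round cap of radius $\pi/3$ about $-e$. Its metric does not depend on the remaining choices, and $d\beta$ is supported in its interior. The curvatures of the $\omega_\lambda$ and their derivatives have a common bound on $U$. Take the corresponding $\Lambda$ from Proposition~\ref{prop:connection} and put $a=2\Lambda$. Then $-\Hess(a\cos(\ell-t))\ge\Lambda g_B$ on $U$.

\emph{The profiles.} Choose $\kappa\ge1$ such that the infinitesimal action $K_y:\im\HH\to T_yS(V_0)$ has norm at most $\kappa$ for all $y\in S(V_0)$. We will choose $F$, and an extension $\Phi(t)$ of $a\cos(\ell-t)$ from $U$ to $B$, so that
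\begin{equation}\label{eq:profiles}
-\frac{F''}F>\kappa^2F^2(\Phi'')_+,\qquad
\frac{1-F'^2}{F^2}>2\kappa^2F(F'\Phi')_+
\end{equation}
on $[0,\ell]$. At the poles the left sides are understood as limits.

Fix a smooth nondecreasing function $\chi_0$ on $[0,1]$ which equals $0$ near $0$ and $1$ near $1$. Choose $0<\delta<1$ and $\eta>0$ with
\[
\delta^3\kappa^2a\,(2+\sup\chi_0')<1,\qquad
\eta\le\min\Bigl\{\frac12,\frac1{4\kappa^2a}\Bigr\}.
\]
Put $t_1=\delta\arccos\eta$, so that $t_1>\delta$. Define
\[
F(t)=\delta\sin(t/\delta)\quad(t\le t_1),\qquad
F(t)=\sin(\ell-t)\quad(t\ge\ell-\pi/2).
\]
For large $\ell$, the chord joining these two graphs has slope strictly between $0$ and $F'(t_1)=\eta$. We may therefore extend $F$ smoothly between them with $F''<0$. Let $\Phi'=a\chi_0(t/\delta)$ on $[0,\delta]$. On $[\delta,\ell]$ let $\Phi'$ be nonincreasing, with $\Phi=a\cos(\ell-t)$ on $U$. Thus $0\le\Phi'\le a$ everywhere.

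On $[0,t_1]$ both left sides of \eqref{eq:profiles} equal $\delta^{-2}$. The right sides are at most $\kappa^2a\delta\sup\chi_0'$ and $2\kappa^2a\delta$, so the inequalities hold there. On $[t_1,\ell]$ we have $\Phi''\le0$, which gives the first inequality. The second is immediate where $F'\le0$. Where $F'>0$ we have $F\le1$ and $F'\le\eta$, so its left side is at least $3/4$ and its right side is at most $1/2$.

\emph{The product connection.} For $0\le\vartheta\le1$ put $r^2=\varepsilon e^{\vartheta\varepsilon\Phi}$. We claim that, for small $\varepsilon$ and all $\vartheta$, the metric $G_0$ is positive on horizontal planes.

Right translations are isometries commuting with $\star$, so it suffices to work at $u=1$. Away from the poles, use orthonormal components for the three factors of the doubly warped product $G_0$. A horizontal vector has the form
\[
c\,\partial_t+X+JX,\qquad J=-\frac FrK_y^*,\qquad\|J\|\le\frac{\kappa F}r,
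\]
with $X$ tangent to $S(V_0)$. Take two independent horizontal vectors, with components $(c_1,X)$ and $(c_2,Y)$, and put $Z=c_1Y-c_2X$. Then $Z$ and $X\wedge Y$ do not both vanish. The unnormalised sectional curvature of this pair is
\begin{align*}
&-\frac{F''}F|Z|^2-\frac{r''}r|JZ|^2+\frac{1-F'^2}{F^2}|X\wedge Y|^2\\
&\qquad+\frac{1-r'^2}{r^2}|JX\wedge JY|^2-\frac{F'r'}{Fr}|X\otimes JY-Y\otimes JX|^2.
\end{align*}
A unimodular change of the pair makes $X$ and $Y$ orthogonal, which shows that
\[
|X\otimes JY-Y\otimes JX|^2\le2\|J\|^2|X\wedge Y|^2.
\]
For small $\varepsilon$ we have $r^2\ge\varepsilon/2$ and $|r'|<1$. Moreover
\[
\frac{r'}r=\frac{\vartheta\varepsilon\Phi'}2,\qquad
\frac{r''}r=\frac{\vartheta\varepsilon\Phi''}2+\frac{\vartheta^2\varepsilon^2\Phi'^2}4.
\]
The curvature is consequently at least
\[
\Bigl(-\frac{F''}F-\kappa^2F^2(\Phi'')_+-\frac{\varepsilon\kappa^2F^2\Phi'^2}2\Bigr)|Z|^2
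+\Bigl(\frac{1-F'^2}{F^2}-2\kappa^2F(F'\Phi')_+\Bigr)|X\wedge Y|^2.
\]
By \eqref{eq:profiles} and compactness, both coefficients are positive for small $\varepsilon$. At a pole the horizontal planes are tangent to $B$ and have the curvature of $g_B$. This proves the claim.

\emph{The path.} Take $\vartheta=1$, and fix $\varepsilon$ small enough for both the claim and Proposition~\ref{prop:connection}. Over $U$, that proposition makes every $G_\lambda$ positively curved. Away from the support of $d\beta$ we have $G_\lambda=G_0$, and the claim applies. Thus $(k_\lambda)$ is a path.

Next we join $k_0$ to $\rd$. First decrease $\vartheta$ to $0$; the claim shows that positivity is preserved. The radius is now constant, and the quotient metric is a Cheeger deformation of $g_B$ \cite{Ch}. These deformations are positively curved, depend smoothly on $r^{-2}$, and equal $g_B$ at $r^{-2}=0$. Finally join $g_B$ to $\rd$ through rotationally symmetric metrics. Let $\alpha$ be the resulting path, traversed from $\rd$ to $k_0$. In view of \eqref{eq:gauge}, we may concatenate $\alpha$, then $(k_\lambda)$, and then the reverse of $\sigma_\beta^*\alpha$. This path runs from $\rd$ to $\sigma_\beta^*\rd$.

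It remains to check that the path is adapted. The involution $\iota_E$ fixes $e$ and commutes with $S^3$, so it preserves every metric of $\alpha$. Choose a neighbourhood of $S(E)$ which is invariant under $S^3$ and $\iota_E$, and on which $\beta\circ\iota_E=\beta$. There $\iota_E$ preserves each $k_\lambda$ and commutes with $\sigma_\beta$. Hence it also preserves the metrics of $\sigma_\beta^*\alpha$ there.
\end{proof}

\subsection{A positively curved disk from a path}
A \emph{marked path} on $S(V)$ is a path $\gamma=(g_\tau)$ together with a diffeomorphism $\varphi$ such that $g_1=\varphi^*\rd$. The marking specifies how the last slice is closed up.

\begin{lemma}\label{lem:disk}
Let a compact smooth family of marked paths on $S(V)$ be given, with $\dim V\ge3$. There are functions $f,\tau:[0,s_1]\to[0,1]$, the same for the whole family, such that for each member
\begin{equation}\label{eq:disk}
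ds^2+f(s)^2g_{\tau(s)}
\end{equation}
defines a smooth positively curved metric on a disk $D(\gamma)$. The slice $s=s_1$ is collapsed to the centre, and $(s,y)\mapsto(s_1-s)\varphi(y)$ identifies $D(\gamma)$ with a Euclidean ball. On $[0,1]$ one has $\tau=0$ and $f(s)=\sqrt{1-s^2/T^2}$ for a constant $T$. Near $s_1$ one has $\tau=1$.
\end{lemma}
\begin{proof}
Let $c>0$ be a lower bound for the sectional curvatures of all the $g_\tau$. Below, $C$ denotes a constant depending only on the family and on a fixed smooth function $\chi:\R\to[0,1]$ which vanishes on $(-\infty,1/4]$ and equals $1$ on $[1/2,\infty)$. For $0<\zeta<1$ and $T>0$ put
\[
x=\frac sT,\qquad f=\sqrt{1-x^2},\qquad
\tau=\chi(\zeta\artanh x),\qquad w=\frac1{T(1-x^2)}
\]
on the range $0\le x\le x_1=\tanh(1/\zeta)$. With primes denoting $s$-derivatives,
\[
-\frac{f''}f=w^2,\qquad \Bigl|\frac{f'}f\Bigr|\le w,\qquad
|\tau'|\le C\zeta w,\qquad|\tau''|\le C\zeta w^2.
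\]

Write $H=\frac12g_\tau^{-1}\partial_\tau g_\tau$. The slices have shape operator $\mathcal S=(f'/f)I+\tau'H$, so the radial curvature operator is
\[
-\mathcal S'-\mathcal S^2
=-\frac{f''}fI-\Bigl(\tau''+2\tau'\frac{f'}f\Bigr)H-\tau'^2(\partial_\tau H+H^2).
\]
Let $X,Y$ be orthonormal vectors tangent to a slice. The scalar part of $\mathcal S$ is parallel along the slice and does not enter the Codazzi equation. The last formula and the equations of Gauss and Codazzi give
\begin{align*}
\langle R(\partial_s,Y)Y,\partial_s\rangle&\ge(1-C\zeta)w^2,\\
\langle R(X,Y)Y,X\rangle&\ge cf^{-2}-Cw^2,\\
|\langle R(X,Y)Y,\partial_s\rangle|&\le C\zeta w/f.
\end{align*}
First fix $\zeta$ with $C\zeta\le1/2$ and $C^2\zeta^2<c/4$. This fixes $x_1<1$. Then take $T$ so large that $Cw^2\le c/2$ and $|f'|<1$ for $x\le x_1$, and that $\tau=0$ for $s\le1$.

Every two-plane is spanned by $Y$ and $a_1\partial_s+a_2X$ for some such $X,Y$ and some $(a_1,a_2)\ne0$. Its unnormalised curvature is at least
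\[
\frac{w^2}2a_1^2-\frac{2C\zeta w}f|a_1a_2|+\frac c{2f^2}a_2^2,
\]
which is positive because $C^2\zeta^2<c/4$.

Near $x=x_1$ we have $\tau=1$ and $-1<f'<0$. Keep $\tau=1$ from there on. Continue $f$ smoothly with $f''<0$ until it ends in an arc $\delta\sin((s_1-s)/\delta)$, for a small $\delta>0$. In the coordinates given by $\varphi$, this last part is a smooth rotationally symmetric metric of positive curvature.
\end{proof}

Suppose two members $(\gamma_0,\varphi_0)$ and $(\gamma_1,\varphi_1)$ of the family have the same initial metric $h$. Since $f$ is even near $s=0$, the two disks join to form a smooth positively curved manifold
\begin{equation}\label{eq:double}
D(\gamma_0)\cup D(\gamma_1)\cong D^n\cup_{\varphi_1\varphi_0^{-1}}D^n,\qquad n=\dim V.
\end{equation}
Its equator $s=0$ is totally geodesic and has induced metric $h$. If the two marked paths depend smoothly on a parameter in $[0,1]$, these manifolds form a smooth bundle over $[0,1]$. A trivialisation of that bundle turns their metrics into a path on one manifold.

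\subsection{Raising the dimension of a deformable metric}

\begin{lemma}\label{lem:suspension}
Let $(g_t)$ be a path on $S(W)$ with $g_0=\rd$ and $\dim W\ge3$. Then there is a path on $S(W\oplus\R)$ which starts at $\rd$ and whose last metric induces $g_1$ on $S(W)$. All its metrics are invariant under $\iota_W$, and under every element of $\Oo(W)$ that preserves all the $g_t$.
\end{lemma}
\begin{proof}
For $t\in[0,1]$, let $\gamma_t$ be the path $\tau\mapsto g_{t(1-\tau)}$, marked by the identity. Apply Lemma~\ref{lem:disk} to this family. Identify the double of $D(\gamma_t)$ with $S(W\oplus\R)$ by making $s$ proportional to latitude. We obtain a path on $S(W\oplus\R)$, indexed by $t$, whose equator has metric $g_t$. Formula \eqref{eq:disk} shows that it has the stated symmetries. Its initial metric is rotationally symmetric and symmetric about the equator. Precede it by a path of such metrics starting at $\rd$.
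\end{proof}

\subsection{The inductive step and completion of the proofs}
The next proposition does not change the metric that it is given. Its output satisfies the same hypothesis as its input, in a dimension larger by eight.

\begin{proposition}\label{prop:step}
Let $b\ge2$ be even, and let $A$ be a standard sphere of dimension $4b-1$ with a deformable metric. Then there are totally geodesic Riemannian inclusions
\[
A\subset N\subset A',
\]
where $N$ is a positively curved exotic sphere of dimension $4b+3$ and $A'$ is a standard sphere of dimension $4b+7$ with a deformable metric.
\end{proposition}
\begin{proof}
We use $E\subset V$, $\sigma$ and $Q$ from Section~\ref{subsec:data}.

\emph{The equator.} Choose a subspace $W\subset E$ of codimension three; it need not be invariant under $S^3$. Since $\dim W=4b$ and $A$ is deformable, we can identify $A$ with $S(W)$ so that a path joins $\rd$ to the metric of $A$. Apply Lemma~\ref{lem:suspension} three times to reach $E$, and four more times to reach $V$. We obtain a path on $S(V)$ from $\rd$ to a metric $h$, invariant under the reflections in all seven new coordinates. In particular it is adapted to $E$. The sphere $S(W)$ is the common fixed set of these reflections. It is therefore totally geodesic for $h$, and by construction it is isometric to $A$. Let $\alpha$ be this path traversed from $h$ to $\rd$.

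\emph{The ambient sphere.} Theorem~\ref{thm:path} gives a path $\gamma$ from $\rd$ to $\sigma^*\rd$ which is adapted to $E$. Choose a smooth curve $Q_\lambda$ in $\SO(V)$ from $Q_0=I$ to $Q_1=Q$. Let $\gamma_\lambda$ be $\alpha$ followed by $Q_\lambda^*\gamma$. It starts at $h$ and is marked by $\sigma Q_\lambda$. Also consider the tails
\[
\gamma^\lambda(\tau)=\gamma_0\bigl(\lambda+(1-\lambda)\tau\bigr),\qquad0\le\lambda\le1,
\]
all marked by $\sigma$. Apply Lemma~\ref{lem:disk} to the paths $\gamma_\lambda$ and $\gamma^\lambda$ together, and define
\[
A'=D(\gamma_0)\cup D(\gamma_1).
\]

The family $D(\gamma_0)\cup D(\gamma_\lambda)$ joins $A'$ to the double of $D(\gamma_0)$. The doubles of the disks $D(\gamma^\lambda)$ join this in turn to the double of $D(\gamma^1)$. The path $\gamma^1$ is constant and round, so the last metric is a rotationally symmetric metric on the standard sphere. Hence $A'$ is a standard sphere and its metric is deformable.

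\emph{The submanifold.} Both $\gamma_0$ and $\gamma_1$ are adapted to $E$. For $\gamma_1$ this uses that $Q$ commutes with $\iota_E$. The intermediate paths $\gamma_\lambda$ need not be adapted.

Let $N\subset A'$ be the closure of the union of the two copies of $[0,s_1)\times S(E)$. The markings $\sigma$ and $\sigma Q$ preserve $S(E)$. In the coordinates at either centre, $N$ is therefore a ball in the linear subspace $E$, so it is a smooth closed submanifold. Away from the two centres, $(s,y)\mapsto(s,\iota_Ey)$ is an isometry near $N$ with fixed set $N$. The second fundamental form of $N$ vanishes there, and by continuity it vanishes at the centres too. Thus $N$ is totally geodesic and positively curved.

The equator of $A'$ is totally geodesic and contains $S(W)=A$ as a totally geodesic submanifold. Since $W\subset E$, it follows that $A$ is a totally geodesic submanifold of $N$.

Finally, restricting \eqref{eq:double} to $E$ shows that $N$ consists of two disks glued by $\sigma_ER\sigma_E^{-1}$. The reflection $R$ extends over the disk, so we may compose this gluing map with $R^{-1}$. Hence
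\[
N\cong\Sigma(R^{-1}\sigma_ER\sigma_E^{-1}),
\]
which is exotic by Proposition~\ref{prop:exotic}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Start with the round $S^7$. Suppose that $S^{8j-1}$ has been constructed with a deformable metric. Proposition~\ref{prop:step} with $b=2j$ gives
\[
S^{8j-1}\subset\Sigma^{8j+3}\subset S^{8j+7},
\]
where the last metric is again deformable. No earlier metric is altered, so induction on $j$ produces the infinite sequence.
\end{proof}

\begin{proof}[Proof of Theorem B]
Consider the orientation-preserving diffeomorphisms $\varphi$ of $S^{n-1}$ for which a path joins $\rd$ to $\varphi^*\rd$. They form a group, since paths can be reversed, pulled back and concatenated. By Lemma~\ref{lem:normal} and Theorem~\ref{thm:path}, applied with $E=V$, this group contains a gluing map for each summand of $\Sigma^n$. Hence $\Sigma^n=\Sigma(\varphi)$ for some $\varphi$ in the group. Let $\gamma$ be a path from $\rd$ to $\varphi^*\rd$, and form the disk $D(\gamma)$.

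For $0\le s\le1$ its metric is $ds^2+f^2\rd$, where $f$ is strictly concave, $f(0)=1$ and $f'(0)=0$. The chord from $(0,1)$ to $(1,f(1))$ thus has slope strictly between $f'(1)$ and $0$. So there is a smooth function $\tilde f$ which equals $\cos s$ on $[-\pi/2,0]$, equals $f$ for $s\ge1$, and satisfies $\tilde f''<0$ on $[0,1]$. On this interval $|\tilde f'|\le|f'(1)|<1$, and therefore $ds^2+\tilde f^2\rd$ is positively curved. Replacing $f$ by $\tilde f$ closes $D(\gamma)$ with a unit hemisphere. The resulting manifold is $\Sigma(\varphi)$.
\end{proof}

\section*{Verification}
No computer calculation is used. Apart from classical results, the proofs of Theorems~A and~B rely on the properties of star spheres in Section~\ref{sec:preliminaries} and on two statements from recent preprints, Theorem~\ref{thm:gg} and Proposition~\ref{prop:connection}. As a check on Section~\ref{sec:topology}, take $b=2$. Expanding \eqref{eq:series} gives
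\[
r_2=\frac12\Bigl(\frac1{1512}-\frac{61}{187488}\Bigr)=\frac1{5952},
\]
in agreement with \cite{DHZ,GG2}. Since $k_0(3)=12\cdot15$, the first exotic term $\Sigma^{11}$ has Eells--Kuiper invariant $\pm15/248$.

\end{document}
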